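\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{ass}[teo]{Assumption}
\newtheorem{rmk}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Sb}{\mathcal{S}}
\newcommand{\XX}{\mathscr{X}}
\newcommand{\Lp}{\mathscr{L}_p}
\newcommand{\Hf}{{\boldsymbol f}}
\newcommand{\Hg}{{\boldsymbol g}}
\newcommand{\Hh}{{\boldsymbol h}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\bal}{\mathrm{bal}}
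\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pf}{pf}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Col}{Col}

\begin{document}

\title[The main conjecture for triple products]{Diagonal classes and the Iwasawa main conjecture for triple products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove one divisibility in the Iwasawa main conjectures for a triple of Hida families, none of which needs to have complex multiplication. The squares of the three unbalanced $p$-adic $L$-functions, and the square of the index of the big diagonal class, bound the corresponding Selmer groups. The divisibilities are integral and hold in all three variables, under hypotheses on the residual representations and a non-congruence hypothesis on one family. They are equalities when the three $p$-adic $L$-functions have no common factor.
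\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

\subsection{Main results}
Fix a prime $p\geq 7$ and three primitive Hida families $\Hf,\Hg,\Hh$, of tame levels $N_\Hf,N_\Hg,N_\Hh$, whose tame characters have trivial product. Let $N$ be a common multiple of the three levels with $p\nmid N\varphi(N)$, and let $\RR$ be the completed tensor product of the three coefficient rings. We write $V$ for a self-dual twist of the tensor product $V_\Hf\otimes V_\Hg\otimes V_\Hh$ of the associated Galois representations. A bar denotes reduction modulo the maximal ideal.

The classical points of $\RR$ fall into a balanced range, where the weights form a triangle, and three unbalanced ranges, where one weight dominates. Each range has its own local condition at $p$. This gives four Selmer groups, with Pontryagin duals $\XX_\bal,\XX_\Hf,\XX_\Hg,\XX_\Hh$. We fix an arbitrary choice of test vectors of level $N$. It determines:
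\begin{itemize}
\item[(i)] the big diagonal class $\kappa\in\Sel_\bal(V)$ of Darmon--Rotger \cite{DR22} and Bertolini--Seveso--Venerucci \cite{BSV22};
\item[(ii)] for $\xi\in\{\Hf,\Hg,\Hh\}$, the square root $p$-adic $L$-function $\Lp^\xi\in\RR$ of the range dominated by $\xi$, normalized by the congruence number of $\xi$.
\end{itemize}
Suppose that $\gcd(N_\Hf,N_\Hg,N_\Hh)$ is squarefree and that all finite root numbers are $+1$. Hsieh \cite[Theorem A]{Hsi21} then gives test vectors (after a twist of the triple which does not alter $V$) for which $(\Lp^\xi)^2$ interpolates the central values, divided by the square of Hida's canonical period and multiplied by the expected local factors. For such a choice, the main conjectures (see \cite{Gre94} and \cite[\S7.3]{ACR}) predict that
\begin{equation}\label{IMC}
\Char(\XX_\xi)=(\Lp^\xi)^2,\qquad \Char(\XX_{\bal,\tors})=\Char\big(\Sel_\bal(V)/\RR\kappa\big)^2 .
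\end{equation}

\begin{ass}\label{ass}
The following conditions are in force throughout the paper.
\begin{itemize}
\item[(Im)] The representation $\bar V_\Hg\otimes\bar V_\Hh$ is absolutely irreducible. The image of $G_{\Q(\mu_{Np})}$ in $\Aut(\bar V_\Hf)\times\Aut(\bar V_\Hg)\times\Aut(\bar V_\Hh)$ contains $\SL_2(\F_p)\times\{1\}\times\{1\}$. It also contains an element whose components have eigenvalues $\bar a^{\pm1}$, $\bar b^{\pm1}$, $\bar c^{\pm1}$, where $\bar a\bar b\bar c=1$ and $\bar a,\bar b,\bar c\neq\pm1$.
\item[(Loc)] Each $\bar V_\xi$ is $p$-distinguished, the trivial character is not a Jordan--H\"older factor of $\bar V|_{G_{\Q_p}}$, and $H^0(\Q_q,\bar V)=0$ for all primes $q\mid N$.
\item[(Cong)] The local component attached to $\Hf$ of Hida's Hecke algebra of tame level $N_\Hf$ is the Iwasawa algebra. In other words, $\Hf$ has no congruences at its own level.
\end{itemize}
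\end{ass}

Let $R$ be any complete Noetherian local normal domain of characteristic zero, with finite residue field, equipped with a local homomorphism $\RR\to R$. We base change all of the above to $R$ without changing notation. The main example is the normalization of a component of $\RR$. Families in fewer variables and single points are also allowed.

\begin{teo}[cf. Theorem \ref{mainbody}]\label{thmA}
Under Assumption \ref{ass}, the following statements hold over $R$.
\begin{itemize}
\item[(a)] If $\kappa\neq0$, then $\Sel_\bal(V)$ and $\XX_\bal$ have rank one and
\[
\Char_R(\XX_{\bal,\tors})\supseteq\Char_R\big(\Sel_\bal(V)/R\kappa\big)^2 .
\]
\item[(b)] Let $\xi\in\{\Hf,\Hg,\Hh\}$. If $\Lp^\xi\neq0$, then $\XX_\xi$ is torsion and
\[
\Char_R(\XX_\xi)\supseteq(\Lp^\xi)^2 .
\]
\item[(c)] If no height one prime of $R$ contains all of $\Lp^\Hf,\Lp^\Hg,\Lp^\Hh$, then the four equalities \eqref{IMC} hold over $R$.
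\end{itemize}
\end{teo}

The prime $p$ is not inverted. Part (c) applies, for instance, as soon as one of the three functions takes a unit value at one point. At classical points we obtain the upper bounds predicted by the Bloch--Kato conjecture.

\begin{cor}\label{corB}
Let $\nu:\RR\to\OO$ be a classical point, where $\OO$ is the ring of integers of a $p$-adic field. Let $S_\nu$ be the Bloch--Kato Selmer group of $V_\nu\otimes\Q_p/\Z_p$, and let $\ind(\kappa_\nu)$ be the exponent of the largest power of a uniformizer dividing $\kappa_\nu$ in $H^1(\Q,V_\nu)$.
\begin{itemize}
\item[(a)] If $\nu$ is balanced and $\kappa_\nu\neq0$, then $S_\nu$ has corank one, and its quotient by the maximal divisible submodule has length at most $2\ind(\kappa_\nu)$.
\item[(b)] If $\nu$ is dominated by $\xi$, then $\len S_\nu\leq 2\ord\Lp^\xi(\nu)$. Equality holds, with both sides possibly infinite, if one of $\Lp^\Hf,\Lp^\Hg,\Lp^\Hh$ is a unit of $\RR$.
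\item[(c)] If $\nu$ is dominated by $\xi$, $\Lp^\xi(\nu)=0$ and $\kappa_\nu\neq0$, then $S_\nu$ has corank two.
\end{itemize}
\end{cor}

Weight $(2,1,1)$ is allowed. There, (b) bounds the $p$-part of the Tate--Shafarevich group of an elliptic curve twisted by a tensor product $\varrho_g\otimes\varrho_h$ of odd Artin representations, and (c) is one direction of the rank two prediction of \cite{DR16}.

\begin{rmk}
We indicate two situations in which Assumption \ref{ass} holds.

(i) Take non-CM newforms of weights $k_1,k_2,k_3\geq3$, with even sum and characters of trivial product, no two of which are twists of Galois conjugates of each other. Suppose that $k_1+k_2+k_3-2k_i\notin\{0,2\}$ for each $i$. Then the assumption excludes only finitely many of the primes at which the three forms are ordinary. For (Im) one uses the large image theorems in \cite{Loe17}. The condition on the weights ensures that inertia at $p$ has no trivial factor on $\bar V$.

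(ii) Take a non-CM elliptic curve $E/\Q$ and odd icosahedral representations $\varrho_g,\varrho_h$ with inverse determinants and different projective kernels. Then (Im) holds for large $p$, with $\bar a=\bar b=\bar c$ a primitive cube root of unity. Outside a finite set, the other conditions hold when $p$ is ordinary for $E$, Frobenius at $p$ is non-scalar under $\varrho_g$ and $\varrho_h$, and $a_p(E)^m\not\equiv1\pmod p$ for a certain fixed $m$. These primes have positive density.
\end{rmk}

\subsection{Comparison with the existing literature and proof strategy}
Marannino \cite{Mar24} extends the reciprocity laws for diagonal classes to forms which are supercuspidal at $p$, with applications to Iwasawa theory in view. Such applications need an Euler system, and so far this has come from a factor with complex multiplication. The closest result to ours is due to Alonso--Castella--Rivero \cite[Theorem D]{ACR}. They prove the divisibility in Theorem \ref{thmA}(b) when $\xi$ is a CM family, in one variable and after inverting $p$, using the method of Jetchev--Nekov\'a\v r--Skinner \cite{JNS}. The constructions in \cite{CD}, \cite{Mar25} and \cite{ABCL} also require at least one CM factor.

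Without such a factor, \cite{DR17} and \cite{BSV20} use finitely many classes to control Mordell--Weil groups and localizations at $p$ of Selmer groups. Level raising gives results in rank zero and one for twisted triple products \cite{Liu16} and for symmetric cubes \cite{Wan20}. We know of no earlier divisibility in \eqref{IMC} for three families without complex multiplication.

\medskip
In the CM case, following Lei--Loeffler--Zerbes \cite{LLZ15}, one adds tame level at primes $\ell$ and recognizes the resulting Hecke module as an induced representation of a ray class group. We keep the tame level and give up the class group. For any $\Hf$, the level structure of Taylor--Wiles \cite{TW95} deforms $V_\Hf$ over the group ring of the $p$-part of $\F_\ell^\times$. We place the cycles of \cite{DR22} at this level and show that they satisfy a norm relation whose Euler factor is the Fricke polynomial $xyz-x^2-y^2-z^2+4$ in the three Hecke operators at $\ell$.

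The deformation is not a twist, so there is no tower of fields and the derivative operators of Kolyvagin \cite{Kol90} are not available. We use instead the leading term of the deformed class, in the spirit of \cite{Dar92}. Our auxiliary primes behave like the split primes of \cite{JNS}, but we use no result of that work. With enough of them, the leading term lies in the kernel of a \emph{generic} alternating matrix which specializes to a presentation of the Selmer group. That kernel is generated by Pfaffians, and this gives a bound with no error term at every point of $\RR$. Theorem \ref{thmA} follows by specialization, as in \cite{MR04}, \cite{How04} and \cite{Och05}. The description of Selmer groups by Lagrangians and alternating matrices is familiar from \cite{BKLPR}, and the kernel of the generic matrix was determined in \cite{BE77}.

\subsection{An overview of what remains open}
We do not prove the opposite divisibility outside the situation of Theorem \ref{thmA}(c), nor that $\kappa$ is non-zero when the finite root numbers are $+1$. The balanced $p$-adic $L$-function of \cite{Hsi21}, which exists when the product of the finite root numbers is $-1$, is not treated. Neither are the families of infinite slope which motivate \cite{Mar24}.

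\subsection*{Notation and conventions}
Let $L/\Q_p$ be a finite extension whose residue field contains the eigenvalues of all elements in the images of the $\bar V_\xi$ and equals the residue field of $\RR$. Put $\Lambda=\OO_L[\![1+p\Z_p]\!]$, and let $\Lambda_r$ be its quotient $\OO_L[(1+p\Z_p)/(1+p^r\Z_p)]$. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$. Correspondences act covariantly on cycles and on cohomology. The characteristic ideal of a non-torsion module is $0$. An \emph{$\OO$-point} of a ring is a local homomorphism to the ring of integers $\OO$ of a finite extension of $L$. We write $\pi$ for a uniformizer of $\OO$ and $\F$ for its residue field.

\section{The big diagonal class and its Selmer groups}
This section defines the objects of the introduction. We include the construction of $\kappa$, because we repeat it at tame level in Section \ref{tame}.

\subsection{Galois representations}\label{galois}
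The curve $X_1(N_\xi p^r)$ classifies triples $(E,P_0,P)$, with points $P_0$ of order $N_\xi$ and $P$ of order $p^r$. We use the correspondences
\[
T_\ell(E,P_0,P)=\sum_{C}(E/C,P_0,P),\qquad U_p(E,P_0,P)=\sum_{P'}(E/\langle p^{r-1}P\rangle,P_0,P').
\]
Here $\ell\nmid Np$, $C$ runs over the subgroups of order $\ell$, and $P'$ runs over the solutions of $pP'=P$ modulo $\langle p^{r-1}P\rangle$. The map $\beta(E,P_0,P)=(E/\langle p^rP\rangle,P_0,P)$ from level $r+1$ to level $r$ commutes with them.

Let $V_{\xi,r}$ be the localization of $H^1_{\text{\'et}}(X_1(N_\xi p^r)_{\bar\Q},\OO_L)$ at the ordinary maximal ideal of $\xi$, and let $\TT_{\xi,r}$ be the Hecke algebra acting on it. Let $V_\xi$ and $\TT_\xi$ be the inverse limits under $\beta_*$. Since $\bar V_\xi$ is irreducible and $p$-distinguished, the following facts hold (see \cite[\S2.1]{Wil95}, \cite{Oht00} and \cite[\S7]{KLZ17}).
\begin{itemize}
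\item[(i)] $V_\xi$ is free of rank two over $\TT_\xi$, and $V_\xi\otimes_\Lambda\Lambda_r=V_{\xi,r}$.
\item[(ii)] $\det V_\xi=\varepsilon^{-1}\chi_\xi$, where $\chi_\xi$ is the character of the diamond operators. For a prime $\ell\equiv1\pmod{Np^r}$, the geometric Frobenius has characteristic polynomial $X^2-T_\ell X+\ell$ on $V_{\xi,r}$.
\item[(iii)] There is a $G_{\Q_p}$-stable free direct summand $V_\xi^+$ of rank one. At level $r$ it has Hodge--Tate weight $0$, and the quotient $V_\xi^-$ has weight $-1$.
\end{itemize}
The character $\chi_\Hf\chi_\Hg\chi_\Hh$ is even and factors through $\varepsilon$. We fix one of the two square roots $\Xi$ of its inverse which factor through $\varepsilon$, and set
\[
V_r=V_{\Hf,r}\otimes V_{\Hg,r}\otimes V_{\Hh,r}(2)\otimes\Xi,\qquad \TT_r=\TT_{\Hf,r}\otimes\TT_{\Hg,r}\otimes\TT_{\Hh,r},
\]
with tensor products over $\OO_L$. Then $V$ is the base change of $\varprojlim V_r$ to $\RR$, or to $R$. It carries a perfect alternating pairing with values in $R(1)$. The first two conditions in (Im) show that $\bar V$ is absolutely irreducible.

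Let $F^\Hf\subset V$ be the twist of $V_\Hf^+\otimes V_\Hg\otimes V_\Hh$, define $F^\Hg$ and $F^\Hh$ likewise, and put
\[
F^\bal=(F^\Hf\cap F^\Hg)+(F^\Hf\cap F^\Hh)+(F^\Hg\cap F^\Hh).
\]
These four submodules are Lagrangian. The quotient $D_\xi=F^\bal/(F^\bal\cap F^\xi)$ is free of rank one.

\subsection{Selmer groups}
Let $G$ be the Galois group of the maximal extension of $\Q$ unramified outside $Np\infty$. By (Loc), local duality and the Euler characteristic formula, we have the following for every $R$-module $B$ of finite length.
\begin{itemize}
\item[(i)] $H^i(\Q_q,V\otimes B)=0$ for all $i$ and all $q\mid N$.
\item[(ii)] If $Y$ is a free subquotient of $V|_{G_{\Q_p}}$, then $H^0(\Q_p,Y\otimes B)=H^2(\Q_p,Y\otimes B)=0$. Hence $H^1(\Q_p,Y)$ is free of the same rank as $Y$ and commutes with base change.
\end{itemize}
For a $G_{\Q_p}$-stable direct summand $F$ of $V$, define
\[
\Sel_F(V\otimes B)=\ker\big(H^1(G,V\otimes B)\to H^1(\Q_p,(V/F)\otimes B)\big),
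\]
and extend the definition to compact and discrete $B$ by passing to limits. Let $\XX_F$ be the Pontryagin dual of $\Sel_F(V\otimes R^\vee)$, where $R^\vee$ is the Pontryagin dual of $R$. We write $\Sel_\bal$, $\XX_\xi$ and so on when $F=F^\bal$ or $F^\xi$. The local conditions dual to those of $\Sel_F$ are those of $\Sel_{F^\perp}$.

\begin{lemma}\label{represent}
We have $\Sel_F(V\otimes B)=\Hom_R(\XX_F,B)$ for every finitely generated $R$-module $B$. The module $\XX_F$ is finitely generated, and its formation commutes with base change.
\end{lemma}
\begin{proof}
The groups $H^0(G,V\otimes B)$ and $H^0(\Q_p,(V/F)\otimes B)$ vanish, so $\Sel_F(V\otimes-)$ is left exact. If $B$ has finite length, choose an exact sequence $0\to B\to(R^\vee)^a\to(R^\vee)^b$ to get the formula. The general case follows by taking limits. Finite generation follows from the finiteness of $\Sel_F(\bar V)$, and base change follows from the formula.
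\end{proof}

\begin{lemma}\label{Hg}
Let $Y$ be a de Rham representation of $G_{\Q_p}$ which is a successive extension of non-trivial characters of Hodge--Tate weights $\leq0$. Then $H^1_g(\Q_p,Y)=0$.
\end{lemma}
\begin{proof}
By \cite[\S3.8]{BK90}, the dimension of this group is the sum of the dimensions of $H^0(\Q_p,Y)$, $D_{\mathrm{dR}}(Y)/\mathrm{Fil}^0$ and $D_{\mathrm{cris}}(Y^*(1))^{\varphi=1}$. The first two spaces are zero by hypothesis. The third is zero because the Frobenius slopes of $Y^*(1)$ are at most $-1$.
\end{proof}

\subsection{Construction of the class $\kappa$}\label{construction}
We follow \cite[\S2]{DR22}. Let $\Omega_r$ be the set of triples of primitive $p^r$-th roots of unity. For $\zeta\in\Omega_r$, let $\CC_r[\zeta]$ be the curve classifying tuples $(E,P_0,P_1,P_2,P_3)$, where $P_0$ has order $N$ and $P_1,P_2,P_3\in E[p^r]$ have Weil pairings
\[
\big(\langle P_2,P_3\rangle,\langle P_3,P_1\rangle,\langle P_1,P_2\rangle\big)=\zeta .
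\]
Choose three degeneracy maps, from tame level $N$ to the tame levels $N_\Hf$, $N_\Hg$ and $N_\Hh$. Applying the $i$-th one to $(E,P_0,P_i)$ gives a map
\[
j=(j_1,j_2,j_3):\CC_r[\zeta]\to X_1(N_\Hf p^r)\times X_1(N_\Hg p^r)\times X_1(N_\Hh p^r).
\]
Let $\ZZ_r[\zeta]$ be the closure of the cycle $j_*\CC_r[\zeta]$. The assignment $\zeta\mapsto\ZZ_r[\zeta]$ is equivariant for $G_\Q$. It is also equivariant for the diamond group $\Delta=((\Z/p^r)^\times)^3$, where $(a_1,a_2,a_3)$ sends $\zeta$ to $(\zeta_1^{a_2a_3},\zeta_2^{a_1a_3},\zeta_3^{a_1a_2})$.

The three maximal ideals are not Eisenstein. After localization, the cohomology of the threefold is therefore concentrated in degree three, where it equals $M=V_{\Hf,r}\otimes V_{\Hg,r}\otimes V_{\Hh,r}$. Every cycle becomes null-homologous under a Hecke operator which is invertible on $M$, and so has an Abel--Jacobi class with values in $M(2)$. The cycles $\ZZ_r[\zeta]$ together give a $\Delta$-invariant class in $H^1(\Q,\Map(\Omega_r,M(2)))$. No subquotient of the coefficient module has $G_\Q$-invariants. The class thus comes from a unique class with coefficients in
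\[
\Map_\Delta(\Omega_r,M(2))=M(2)\otimes_{\TT_r}\Map_\Delta(\Omega_r,\TT_r).
\]
The group $\Delta$ has two orbits on $\Omega_r$, with stabilizer $\pm(1,1,1)$. An element $\sigma\in G_\Q$ acts on $\Omega_r$ as $(u,u,u)$ if $\varepsilon(\sigma)=u^2$, and it swaps the orbits if $\varepsilon(\sigma)$ is not a square. Hence $\Map_\Delta(\Omega_r,\TT_r)$ is the direct sum of the two square roots of $(\chi_\Hf\chi_\Hg\chi_\Hh)^{-1}$. We project to $\Xi$, with bases chosen compatibly in $r$, and apply $(U_p^{\otimes3})^{-r}$. This gives $\kappa_r\in H^1(\Q,V_r)$.

\begin{lemma}\label{selmerclass}
The classes $\kappa_r$ lie in $\Sel_\bal(V_r)$ and are compatible under $\beta_*^{\otimes 3}$.
\end{lemma}
\begin{proof}
At a prime not dividing $Np$, the lattice $V_r$ is unramified and pure of weight $-1$, so every class is unramified. At $p$, the class $\kappa_r$ lies in $H^1_g$ after inverting $p$, because it comes from algebraic cycles \cite[Theorem B]{NN16}. By Lemma \ref{Hg}, its image in $H^1(\Q_p,V_r/F^\bal)$ is torsion. This group is torsion-free by (Loc).

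For the compatibility, let $\zeta'\in\Omega_{r+1}$ have $p$-th power $\zeta$. The cycle $U_p^{\otimes3}\ZZ_r[\zeta]$ is a sum over triples $(P_i')$ with $pP'_i=P_i$, each $P_i'$ being taken up to multiplication by $1+p^r\Z$. As $p$ is odd, each such class of triples has exactly one member with Weil pairings $\zeta'$. Hence $\beta^{\otimes3}_*\ZZ_{r+1}[\zeta']=U_p^{\otimes3}\ZZ_r[\zeta]$.
\end{proof}

By a \emph{choice of test vectors} we mean an $\RR$-linear combination of triples of degeneracy maps. The class $\kappa\in\Sel_\bal(V)$ is the corresponding combination of the classes $\varprojlim\kappa_r$.

\subsection{The explicit reciprocity law}
The function $\Lp^\Hf$ is obtained by Hida's method. One pulls back $\Hg$ and $\Hh$ along the chosen degeneracy maps, multiplies one by a $p$-adic power of Serre's derivative of the $p$-depletion of the other, and takes the ordinary part of the trace along the remaining map. One then extracts the coefficient of the family dual to $\Hf$ and multiplies by a generator of the congruence ideal. The functions $\Lp^\Hg$ and $\Lp^\Hh$ are defined symmetrically.

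Choose a basis of the rank one module $H^1(\Q_p,D_\xi)$, and let $\Col^\xi(\kappa)$ be the coordinate of the image of $\kappa$ in it.

\begin{teo}[Darmon--Rotger, Bertolini--Seveso--Venerucci]\label{ERL}
There is a non-zero $c_0\in\Z_p$, independent of $\xi$, such that $\Lp^\xi$ and $c_0\Col^\xi(\kappa)$ generate the same ideal.
\end{teo}

This is the reciprocity law of \cite[\S5]{DR22} and \cite[Theorem A]{BSV22}, in the integral form used in \cite[\S7.3]{ACR}. The law expresses $\Lp^\xi$ through Perrin-Riou's regulator for $D_\xi$, paired with Ohta's differentials. Under (Loc) the regulator is an isomorphism \cite[Theorem 8.2.3]{KLZ17}. So is the pairing, once multiplied by the congruence number \cite[Proposition 10.1.1]{KLZ17}. The constant $c_0$ absorbs the scalar by which the class of \cite{DR22} is normalized, and we do not need its value.

\section{Tame deformations and norm relations}\label{tame}
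In this section we deform $V_r$ and $\kappa_r$ in tame directions. Fix $r$. Let $J$ be a finite set of primes $\ell\equiv1\pmod{Np^r}$ at which Frobenius has distinct eigenvalues on $\bar V_\Hf$, and choose one eigenvalue $\bar\alpha_\ell$ for each. Let $\Delta_\ell$ be the maximal $p$-quotient of $\F_\ell^\times$ and put $\Delta_J=\prod_{\ell\in J}\Delta_\ell$. Let $\tau_\ell$ generate the pro-$p$ part of tame inertia at $\ell$, and let $\delta_\ell$ be its image in $\Delta_\ell$.

\subsection{Taylor--Wiles level structures}
Let $X_J$ be the cover of $X_1(N_\Hf p^r)$ which classifies, for each $\ell\in J$, a subgroup $C\subset E$ of order $\ell$ and an isomorphism $\iota:C\to E[\ell]/C$, the latter up to the kernel of $\F_\ell^\times\to\Delta_\ell$. For $\ell\in J$, put $J'=J\smallsetminus\{\ell\}$. Let $\pi_1,\pi_2:X_J\to X_{J'}$ send $(E,C,\iota)$ to $E$ and to $E/C$ respectively.

The correspondence $U_\ell$ sends $(E,C,\iota)$ to the sum of the $(E/C,C',\iota')$ with $C'\neq E[\ell]/C$, where $\iota'$ is deduced from $\iota$ by the dual isogeny. Multiplication by $\ell$ acts trivially on the level structures away from $\ell$, so
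\begin{equation}\label{Uell}
\pi_{1*}U_\ell=\ell\,\pi_{2*},\qquad\pi_{2*}U_\ell=T_\ell\pi_{2*}-\pi_{1*}.
\end{equation}
Let $V_{\Hf,J}$ be the localization of $H^1_{\text{\'et}}(X_{J,\bar\Q},\OO_L)$ at the maximal ideal given by $\Hf$ and the elements $U_\ell-\bar\alpha_\ell$. Let $\alpha_\ell$ be the root of $X^2-T_\ell X+\ell$ lifting $\bar\alpha_\ell$ in the Hecke algebra of $V_{\Hf,J'}$, and put $\theta_\ell=\pi_{2*}-\alpha_\ell^{-1}\pi_{1*}$. By \eqref{Uell} we have $\theta_\ell U_\ell=\alpha_\ell\theta_\ell$, so $\theta_\ell$ factors through the localization at $U_\ell-\bar\alpha_\ell$.

The next statement is standard (see \cite{TW95} and \cite[\S4.3]{DDT}). It is the only place where (Cong) is used.

\begin{prop}\label{TW}
Let $\ell\in J$.
\begin{itemize}
\item[(a)] The map $\theta_\ell$ induces an isomorphism $V_{\Hf,J}/(\delta_\ell-1)\cong V_{\Hf,J'}$.
\item[(b)] $V_{\Hf,J}$ is free of rank two over $\Lambda_r[\Delta_J]$. It has determinant $\varepsilon^{-1}\chi_\Hf$, and a filtration at $p$ as in \S\ref{galois}.
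\item[(c)] $G_{\Q_\ell}$ acts on $V_{\Hf,J}$ by a sum of two characters. Their values on $\tau_\ell$ are $w^{\pm1}$, where $w+w^{-1}=\delta_\ell+\delta_\ell^{-1}$ and $w\equiv1\pmod{\delta_\ell-1}$.
\end{itemize}
\end{prop}
\begin{proof}
The group $\Delta_J$ acts freely on the open curve, whose localized cohomology is concentrated in degree one and agrees with that of $X_J$. Hence $V_{\Hf,J}$ is free over $\OO_L[\Delta_J]$, and the trace identifies $V_{\Hf,J}/(\delta_\ell-1)$ with the localized cohomology $M_0$ of $X_J/\Delta_\ell$.

No form which is new at $\ell$ contributes to $M_0$, because its Frobenius eigenvalues would have ratio $\ell^{\pm1}\equiv1$. The polynomial $X^2-T_\ell X+\ell$ has distinct roots modulo the maximal ideal, so $M_0$ and $V_{\Hf,J'}$ have the same $\OO_L$-rank. On $X_J/\Delta_\ell$ we have
\[
\theta_\ell\,\pi_1^*=T_\ell-(\ell+1)\alpha_\ell^{-1}=\alpha_\ell-\alpha_\ell^{-1},
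\]
which is a unit. Thus $\theta_\ell:M_0\to V_{\Hf,J'}$ is surjective, and (a) follows.

By (Cong), $V_{\Hf,\emptyset}$ is free of rank two over $\Lambda_r$. By (a) and Nakayama's lemma, $V_{\Hf,J}$ is generated by two elements over $\Lambda_r[\Delta_J]$, and it is free by comparison of $\OO_L$-ranks. The determinant is as stated because scalars act trivially on $(C,\iota)$. For the filtration, take an eigenline of an element of $G_{\Q_p}$ with distinct residual eigenvalues. Its stability can be checked at the characteristic zero points of the reduced ring $\Lambda_r[\Delta_J]$, which come from ordinary forms of weight two.

The splitting in (c) is \cite[Lemma 2.44]{DDT}. At a point where $\Delta_\ell$ acts by $\chi$, local-global compatibility \cite{Car86} shows that inertia acts by $\chi\oplus\chi^{-1}$. This gives the trace of $\tau_\ell$. The congruence holds by (a), since $V_{\Hf,J'}$ is unramified at $\ell$.
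\end{proof}

\subsection{The norm relation}
Let $\CC_J[\zeta]$ classify a point of $\CC_r[\zeta]$ together with, for each $\ell\in J$, an ordered triple $(C_1,C_2,C_3)$ of distinct subgroups of order $\ell$. Such a triple defines an isomorphism $\iota:C_1\to E[\ell]/C_1$, which sends $v$ to the class of the unique $v'\in C_2$ with $v+v'\in C_3$. We define
\[
j=(j_1,j_2,j_3):\CC_J[\zeta]\to X_J\times X_1(N_\Hg p^r)\times X_1(N_\Hh p^r)
\]
as before, with the following changes. The map $j_1$ retains the pairs $(C_1,\iota)$. The map $j_2$ first divides $E$ by all the subgroups $C_2$, and $j_3$ first divides $E$ by all the subgroups $C_3$. Let $\ZZ_J[\zeta]$ be the resulting cycle.

Define $V_J$ as $V_r$, with $V_{\Hf,J}$ in place of $V_{\Hf,r}$. It is free of rank eight over $\TT_r[\Delta_J]$. The procedure of \S\ref{construction} gives $\kappa_J\in H^1(\Q,V_J)$, with $\kappa_\emptyset=\kappa_r$. The first paragraph of the proof of Lemma \ref{selmerclass} shows that $\kappa_J$ is unramified outside $Np$ and $J$, and that it maps to zero in $H^1(\Q_p,V_J/F^\bal)$. Put
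\[
\mathcal P(x,y,z)=xyz-x^2-y^2-z^2+4 .
\]

\begin{prop}\label{norm}
Let $T_1,T_2,T_3$ denote $T_\ell$ acting on the three factors of $V_{J'}$. Then
\[
\theta_\ell(\kappa_J)\equiv\mathcal P(T_1,T_2,T_3)\,\kappa_{J'}\pmod{(\ell-1)H^1(\Q,V_{J'})}.
\]
\end{prop}
\begin{proof}
Write $\ZZ=\ZZ_{J'}[\zeta]$, and let $j_i$ denote the maps at level $J'$. For a point $b$ of $\CC_{J'}[\zeta]$ and a subgroup $C$ of order $\ell$, let $b/C$ be obtained by pushing all the data forward to $E/C$. Since $\ell\equiv1\pmod{Np^r}$, the point $b/C$ again lies on $\CC_{J'}[\zeta]$, and
\[
(b,C)\mapsto(b/C,\,E[\ell]/C)
\]
is an involution of the curve of such pairs. The maps $j_i$ commute with these isogenies.

The cycle $\pi_{2*}\ZZ_J[\zeta]$ is the image of the curve of tuples $(b,C_1,C_2,C_3)$, with distinct $C_i$, under
\[
(b,C_1,C_2,C_3)\mapsto\big(j_1(b/C_1),\,j_2(b/C_2),\,j_3(b/C_3)\big).
\]
We compute it by inclusion and exclusion. The curve of all tuples, with no condition, gives $T_1T_2T_3\ZZ$. The locus $C_1=C_2$ gives $T_3$ applied to the image of $(b,C)\mapsto(j_1(b/C),j_2(b/C),j_3(b))$. By the involution this image is $T_3\ZZ$, so the locus contributes $T_3^2\ZZ$. The loci $C_1=C_3$ and $C_2=C_3$ give $T_2^2\ZZ$ and $T_1^2\ZZ$. The locus $C_1=C_2=C_3$ gives $(\ell+1)\ZZ$. Therefore
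\[
\pi_{2*}\ZZ_J[\zeta]=\big(T_1T_2T_3-T_1^2-T_2^2-T_3^2+2(\ell+1)\big)\ZZ .
\]
For $\pi_{1*}$ the first coordinate is $j_1(b)$, which does not depend on $C_1$. There are $\ell-1$ choices of $C_1$ for each pair $C_2\neq C_3$, so
\[
\pi_{1*}\ZZ_J[\zeta]=(\ell-1)(T_2T_3-T_1)\ZZ .
\]
The claim follows from the functoriality of the Abel--Jacobi map.
\end{proof}

A direct expansion gives the factorization
\begin{equation}\label{fricke}
\mathcal P(a+a^{-1},b+b^{-1},c+c^{-1})=-a^{-2}(1-abc)(1-ab^{-1}c)(1-abc^{-1})(1-ab^{-1}c^{-1}).
\end{equation}

\section{Some linear algebra}
This section contains the algebraic input for our bound. Put $A=\OO/\pi^M$. Let $W$ be a finite free $A$-module with alternating forms $\omega_1,\dots,\omega_k$. Equip $W\oplus W^*$ with the symmetric form $\langle(x,y),(x',y')\rangle=y(x')+y'(x)$. Let $H\subset W\oplus W^*$ be an isotropic free direct summand of the same rank as $W$. Put
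\[
\Sb=\bar H\cap\bar W,\qquad n=\dim_\F\Sb,\qquad\mathcal A=A[\![s_1,\dots,s_k]\!],\qquad\omega(s)=\sum_is_i\omega_i .
\]

\begin{prop}\label{pfaffian}
Suppose that $n\geq2$ and that the $\omega_i$ induce a basis of the space of alternating forms on $\Sb$. Let $z=(x,y)\in H\otimes\mathcal A$ satisfy $y=\omega(s)(x,-)$ and $z(0)\neq0$. Then there is an integer $d$ such that
\[
\len(H\cap W)=M+2d\qquad\text{and}\qquad z(0)\in\pi^dH .
\]
\end{prop}
\begin{proof}
\emph{Step 1: an alternating presentation.} For $h=(x,y)\in H\otimes\mathcal A$, put $\lambda(h)=y-\omega(s)(x,-)$. Choose a direct summand $W'\subset W$ with $\bar W=\Sb\oplus\bar W'$, and let $H'$ be the kernel of $h\mapsto\lambda(h)|_{W'}$.

This map is surjective modulo the maximal ideal. Indeed, a vector of $\bar W'$ killed by its image is orthogonal to $\bar H$, hence lies in $\bar H\cap\bar W'=0$. So $H'$ is a free direct summand of rank $n$. Its reduction contains $\Sb$, and therefore equals $\Sb$.

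Define $\Phi(h,h')=\lambda(h)(x')$ for $h=(x,y)$ and $h'=(x',y')$ in $H'$. This form is alternating, since $H$ is isotropic and $p$ is odd. By Nakayama's lemma, $W'$ and the first components of $H'$ span $W\otimes\mathcal A$. Hence $\ker\lambda$ is the kernel of $\Phi$ on $H'$. In particular $\Phi z=0$. The same argument at $s=0$ identifies $H\cap W$ with $\ker\Phi(0)$.

\emph{Step 2: the matrix is generic.} We work modulo $\pi$. Let $h_a=(x_a,y_a)$ be a basis of $H'$. Then $y_a(0)=0$, and the $x_a(0)$ form a basis of $\Sb$. Isotropy of $\bar H$ gives $y_a(x_b(0))=\langle h_a,h_b(0)\rangle=0$, so $y_a(x_b)$ vanishes to second order in $s$. Thus
\[
\Phi_{ab}\equiv-\omega(s)\big(x_a(0),x_b(0)\big)\pmod{(s_1,\dots,s_k)^2}.
\]
By hypothesis, the entries $\Phi_{ab}$ with $a<b$ form a system of coordinates of $\F[\![s_1,\dots,s_k]\!]$.

\emph{Step 3: the kernel.} If $n$ were even, the determinant of $\Phi$ would be non-zero modulo $\pi$, hence a non-zero-divisor of $\mathcal A$, and $z$ would vanish. So $n$ is odd. Let $\pf(\Phi)\in\mathcal A^n$ be the vector of signed submaximal Pfaffians, so that $\Phi\pf(\Phi)=0$.

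Modulo $\pi$, the matrix $\Phi$ has corank one. The entries of $\pf(\Phi)$ have no common factor as polynomials in the $\Phi_{ab}$, because the $a$-th entry involves no variable from the $a$-th row. By flatness they also generate an ideal of height at least two in the power series ring. That ring is factorial, so $\pf(\Phi)$ generates the kernel of $\Phi$ modulo $\pi$. Subtracting a multiple of $\pf(\Phi)$, dividing by $\pi$ and inducting on $M$, we get $\ker\Phi=\mathcal A\cdot\pf(\Phi)$. Hence $z(0)\in A\cdot\pf(\Phi(0))$.

In a suitable basis, $\Phi(0)$ is the direct sum of the $1\times1$ zero matrix and blocks $\pi^{d_j}\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ with $d_j\leq M$. Put $d=\sum d_j$. Then $\ker\Phi(0)$ has length $M+2d$, and $\pf(\Phi(0))$ is divisible by $\pi^d$.
\end{proof}

\section{The bound at a point}
In this section we fix an $\OO$-point $\nu$ of $\RR$, not necessarily classical. We write $V$, $V_\xi$, $\kappa$ and $\XX=\XX_\bal$ for the specializations at $\nu$.

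\subsection{Statement and first reductions}
\begin{teo}\label{point}
If $\kappa\neq0$, then $\XX$ has rank one and $\len(\XX_\tors)\leq2\ind(\kappa)$.
\end{teo}

By Lemma \ref{represent}, $\kappa$ is a non-zero linear form on $\XX$, so $\XX$ has positive rank. Put $\Sb=\Sel_\bal(\bar V)$ and $n=\dim_\F\Sb$. If $n=1$, then $\XX\cong\OO$ and there is nothing to prove. We assume that $n\geq2$ and set $k=n(n-1)/2$.

\begin{lemma}\label{elements}
Let $K_\infty$ be the field cut out by $V_\Hf$, $V_\Hg$, $V_\Hh$ and $\mu_{Np^\infty}$.
\begin{itemize}
\item[(a)] Some central element of $\Gal(K_\infty/\Q)$ acts on $V$ as $-1$.
\item[(b)] There are elements $\sigma\in G_{\Q(\mu_{Np^\infty})}$ whose eigenvalues $a^{\pm1},b^{\pm1},c^{\pm1}$ on $V_\Hf,V_\Hg,V_\Hh$ lift those in (Im), and for which $\varpi=abc-1$ is non-zero of arbitrarily large valuation.
\end{itemize}
\end{lemma}
\begin{proof}
The group $\Gal(K_\infty/\Q(\mu_{Np}))$ is an extension of the residual image by a pro-$p$ group. An element of order prime to $p$ in the residual image therefore lifts to an element of the same order, which acts trivially on $\mu_{p^\infty}$. A lift of $(-1,1,1)$ proves (a). A lift $\sigma_0$ of the element in (Im) has Teichm\"uller eigenvalues, so it satisfies $abc=1$.

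Let $\mathcal H\subset\SL_2(\OO)$ be the subgroup acting trivially on $V_\Hg$, $V_\Hh$ and $\mu_{Np^\infty}$. The preimage of $\SL_2(\F_p)\times\{1\}\times\{1\}$ acts on these through a pro-$p$ group, and $\SL_2(\F_p)$ is perfect. So the reduction of $\mathcal H$ contains $\SL_2(\F_p)$. As $p\geq7$, this is not a subquotient of any proper algebraic subgroup of $\SL_2$ in characteristic zero. Hence $\mathcal H$ and its open subgroups are Zariski dense in $\SL_2$. We can thus find $h\in\mathcal H$ arbitrarily close to $1$ such that $\sigma=\sigma_0h$ and $\sigma_0$ have different traces on $V_\Hf$. This proves (b).
\end{proof}

We fix $\sigma$ such that $M=\ord\varpi$ exceeds $2\ind(\kappa)$ and $\varpi$ kills $\XX_\tors$. Put $A=\OO/\varpi$. The eigenvalues of $\sigma$ on $V$ other than $(abc)^{\pm1}$ reduce to $\bar a^{\pm2},\bar b^{\pm2},\bar c^{\pm2}$, and none of these is $1$. So $V/\varpi$ is the direct sum of a free module $W_0$ of rank two, fixed by $\sigma$, and a module on which $\sigma-1$ is invertible. Let $\pr$ be the projection to $W_0$. The symplectic form of $V$ restricts to a perfect form $\omega$ on $W_0$.

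Let $\jj=(\varpi,t_1,\dots,t_k)\subset\OO[\![t_1,\dots,t_k]\!]$ and $B=\OO[\![t_1,\dots,t_k]\!]/\jj^{k+2}$. This is a finite ring. We fix $r$ so large that the specialization modulo $\varpi^{k+2}$ factors through $\TT_r$, and that
\begin{equation}\label{bigr}
1+w+\dots+w^{p^r-1}=0\quad\text{in $B$, for all $w\in1+\jj$.}
\end{equation}
In particular $p^r=0$ and $w^{p^r}=1$ in $B$.

\subsection{The auxiliary primes}
Let $K$ be the field cut out by $\mu_{Np^r}$ and the three modules $V_\xi/\varpi^{k+2}$.

\begin{lemma}\label{cheb}
There is a set $Q=\{\ell_1,\dots,\ell_k\}$ of primes not dividing $Np$, with Frobenius elements $\phi_i$ that agree with $\sigma$ on $K$, such that the forms
\[
(z,z')\mapsto\omega\big(\pr z(\phi_i),\pr z'(\phi_i)\big)
\]
are a basis of the space of alternating forms on $\Sb$.
\end{lemma}
\begin{proof}
Lemma \ref{elements}(a) gives $H^1(\Gal(K/\Q),\bar V)=0$, so restriction to $G_K$ is injective on $\Sb$. Let $\Gamma$ be the image of the evaluation homomorphism $G_K\to\Hom_\F(\Sb,\bar V)$. Since $\bar V$ is absolutely irreducible, the $\F$-span of $\Gamma$ has the form $\Hom_\F(\Sb/\Sb_0,\bar V)$. Injectivity of restriction gives $\Sb_0=0$.

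For $v\in\Hom_\F(\Sb,\bar W_0)$, let $q(v)=v^*\omega$. This is a quadratic map with values in the alternating forms on $\Sb$. The values of its polar bilinear map include all decomposable forms, so they span. For $\gamma\in G_K$ we have $z(\gamma\sigma)=z(\gamma)+z(\sigma)$. The forms attached to the elements $\gamma\sigma$ are thus the $q(v_0+v)$ with $v\in\pr\Gamma$, where $v_0(z)=\pr z(\sigma)$. Taking second differences, we see that their span contains the values of the polar map on $\pr\Gamma\times\pr\Gamma$, so it is the whole space. We choose $k$ elements $\gamma\sigma$ which give a basis and apply Chebotarev's theorem.
\end{proof}

The results of Section \ref{tame} apply to every subset of $Q$. Write $\tau_i=\tau_{\ell_i}$. The group $G_{\Q_{\ell_i}}$ acts trivially on $W_0$ and on $A(1)$. Hence $z\mapsto(\pr z(\phi_i),\pr z(\tau_i))$ identifies $H^1(\Q_{\ell_i},V/\varpi)$ with $W_0\oplus W_0$, and the unramified classes with the first summand. From now on we omit $\pr$.

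The cup product on the rank two module $H^1(\Q_{\ell_i},A)$ is alternating and perfect. So the Tate pairing on $H^1(\Q_{\ell_i},V/\varpi)$ is
\[
u_i\big(\omega(z(\phi_i),z'(\tau_i))-\omega(z(\tau_i),z'(\phi_i))\big)
\]
for some $u_i\in A^\times$. Let $W=W_0^{\oplus k}$, and let $\omega_i$ be the form $\omega$ on the $i$-th summand. We obtain an isometry
\begin{equation}\label{isometry}
\bigoplus_iH^1(\Q_{\ell_i},V/\varpi)\cong W\oplus W^*,\qquad x_i=z(\phi_i),\quad y_i=-u_i\,\omega(z(\tau_i),-).
\end{equation}
Let $\Sel^Q$ denote the balanced Selmer group with no condition at the primes of $Q$.

\begin{lemma}\label{lagr}
Localization maps $\Sel^Q(V/\varpi)$ isomorphically onto an isotropic free direct summand $H\subset W\oplus W^*$ of rank $2k$. Moreover $H\cap W=\Sel_\bal(V/\varpi)$ and $\bar H\cap\bar W=\Sb$.
\end{lemma}
\begin{proof}
The local conditions outside $Q$ are self-dual. By global duality \cite[Theorem 2.3.4]{MR04}, the image $H$ is its own orthogonal complement, so it has length $2kM$. In the same way, the image of $\Sel^Q(\bar V)$ has dimension $2k$.

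A class of $\Sel^Q(\bar V)$ which is trivial at $Q$ lies in $\Sb$, and is in the kernel of every alternating form on $\Sb$ by Lemma \ref{cheb}. It is therefore zero. By left exactness we have $\Sel^Q(V/\varpi)[\pi]=\Sel^Q(\bar V)$, and the same holds for the local groups at $Q$. So localization is injective on $\Sel^Q(V/\varpi)$, and $H[\pi]$ has dimension $2k$. It follows that $H$ is free of rank $2k$. It is a direct summand because $A$ is self-injective. Finally, $\bar H$ is contained in the image of $\Sel^Q(\bar V)$ and has the same dimension. The last assertions follow.
\end{proof}

\subsection{The leading term}
The graded ring of the ideal $\jj$ is $A[Y_0,Y_1,\dots,Y_k]$, where $Y_0$ is the class of $\varpi$ and $Y_i$ is the class of $t_i$.

\begin{prop}\label{leading}
There is a homogeneous polynomial $z$ of degree $k$ in $Y_0,\dots,Y_k$, with coefficients in $\Sel^Q(V/\varpi)$, which has the following properties.
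\begin{itemize}
\item[(a)] The coefficient of $Y_0^k$ is a unit multiple of $\kappa$ modulo $\varpi$.
\item[(b)] For each $i$ there are a unit $v_i\in A^\times$ and a linear form $e_i$, in which $Y_0$ has coefficient $1$, such that
\[
e_i\cdot z(\tau_i)=v_iY_i\cdot z(\phi_i)\quad\text{in }W_0[Y_0,\dots,Y_k].
\]
\end{itemize}
\end{prop}
\begin{proof}
For $J\subset Q$, let $B_J$ be the quotient of $B$ by the $t_i$ with $\ell_i\notin J$. By \eqref{bigr}, the point $\nu$ and the rule $\delta_{\ell_i}\mapsto1+t_i$ define a homomorphism $\TT_r[\Delta_J]\to B_J$. We base change $V_J$ and $\kappa_J$ along it without changing notation, and we take the linear combination of classes prescribed by the test vectors. Global cohomology now refers to the Galois group unramified outside $Np\infty$ and $Q$. As $\bar V$ has no invariants, the functor $H^1(V_J\otimes_{B_J}-)$ is left exact.

Let $\ell_i\in J$ and $J'=J\smallsetminus\{\ell_i\}$. Since $\ell_i=1$ in $B$, Propositions \ref{TW} and \ref{norm} give an isomorphism $V_J/t_i\cong V_{J'}$ under which
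\begin{equation}\label{normB}
\kappa_J\mapsto\mathcal P_i\,\kappa_{J'},\qquad\mathcal P_i\in B_{J'}.
\end{equation}
Modulo the $t_j$, the element $\mathcal P_i$ is the value of $\mathcal P$ at the three traces of $\sigma$. By \eqref{fricke}, this is a unit multiple of $\varpi$. In particular $\mathcal P_i\in\jj$.

\emph{Order of vanishing.} We claim that $\kappa_J$ maps to zero in $H^1(V_J/\jj^m)$, where $m=|J|$. This is clear for $m=0$. For $m>0$, the map
\[
B_J/\jj^m\longrightarrow\bigoplus_{\ell_i\in J}B_J/(\jj^m,t_i)
\]
is injective, because a monomial divisible by every $t_i$ with $\ell_i\in J$ lies in $\jj^m$. By left exactness and \eqref{normB}, it suffices to show that each $\mathcal P_i\kappa_{J'}$ vanishes modulo $\jj^m$. Multiplication by $\mathcal P_i$ on $V_{J'}/\jj^m$ factors through $V_{J'}/\jj^{m-1}$, where $\kappa_{J'}$ vanishes by induction. This proves the claim.

Thus $\kappa_Q$ comes from a unique class $\tilde z\in H^1(\jj^kV_Q)$. We identify $V_Q/\jj$ with $V/\varpi$ by composing the maps $\theta_\ell$, and we let $z$ be the image of $\tilde z$ in
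\[
H^1(\jj^kV_Q/\jj^{k+1}V_Q)=H^1(V/\varpi)\otimes_AA[Y_0,\dots,Y_k]_k .
\]
The functor $H^1(\Q_p,(V_Q/F^\bal)\otimes-)$ is left exact by (Loc), and $\kappa_Q$ is balanced at $p$. Hence the coefficients of $z$ lie in $\Sel^Q(V/\varpi)$.

\emph{Proof of (a).} Setting all $t_i$ equal to zero in \eqref{normB} sends $\kappa_Q$ to a unit multiple of $\varpi^k\kappa$. Multiplication by $\varpi^k$ is injective from $H^1(V/\varpi)$ to $H^1(V/\varpi^{k+1})$, and (a) follows.

\emph{Proof of (b).} We drop the index $i$. By Proposition \ref{TW}(c), and because $\phi$ has distinct residual eigenvalues on $V_\Hg$ and on $V_\Hh$, the restriction of $V_Q$ to $G_{\Q_\ell}$ is a sum of eight characters. Exactly two are residually trivial, and their lines lift $W_0$. They are inverse to each other, since the three determinants and the twisting characters are trivial on $G_{\Q_\ell}$ with values in $B$.

Let $\lambda$ and $w$ be the values on $\phi$ and $\tau$ of the one for which $\lambda\equiv abc$ modulo the $t_j$. Then $\lambda-1\in\jj$, and its class $e$ in $\jj/\jj^2$ has $Y_0$-coefficient $1$. By Proposition \ref{TW}(c) we can write $w-1=vt$ with $v\in B$, and $v^2t^2w^{-1}=t^2(1+t)^{-1}$. As $t^2\neq0$ in $B$, the element $v$ is a unit.

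Restrict a cocycle representing $\tilde z$ to $G_{\Q_\ell}$ and project it to this line. The result factors through the group generated by $\phi$ and $\tau$, in which $\phi\tau=\tau^\ell\phi$. Evaluating on both sides gives
\[
\tilde z(\phi)+\lambda\tilde z(\tau)=(1+w+\dots+w^{\ell-1})\,\tilde z(\tau)+w^\ell\tilde z(\phi).
\]
Since $p^r\mid\ell-1$, condition \eqref{bigr} reduces this to
\[
(\lambda-1)\,\tilde z(\tau)=(w-1)\,\tilde z(\phi).
\]
Both sides lie in $\jj^{k+1}/\jj^{k+2}$, where the equation reads $e\cdot z(\tau)=vY\cdot z(\phi)$. On the other line, $\lambda$ and $w$ are replaced by their inverses. This changes the sign of both sides, so the same equation holds there.
\end{proof}

\subsection{End of the proof}
Set $Y_0=1$ and view $z$ as an element of $H\otimes A[\![Y_1,\dots,Y_k]\!]$. The $e_i$ become units, so the series
\[
s_i=-u_iv_iY_i/e_i
\]
form a system of coordinates with the same origin. By \eqref{isometry}, Proposition \ref{leading}(b) says that $z=(x,y)$ satisfies $y=\omega(s)(x,-)$.

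The map $H^1(V)/\varpi\to H^1(V/\varpi)$ is injective and $H^1(V)$ is free. By Proposition \ref{leading}(a), the element $z(0)$ thus generates a module of length $M-\ind(\kappa)>0$. Lemmas \ref{cheb} and \ref{lagr} supply the remaining hypotheses of Proposition \ref{pfaffian}. We obtain an integer $d$ with $z(0)\in\pi^dH$, which forces $d\leq\ind(\kappa)$, and with $\len\Sel_\bal(V/\varpi)=M+2d$. By Lemma \ref{represent} and the choice of $M$,
\[
M\cdot\operatorname{rank}\XX+\len(\XX_\tors)=M+2d\leq M+2\ind(\kappa)<2M .
\]
As $\XX$ has positive rank, Theorem \ref{point} follows.\qed

\section{The main conjecture}
We now pass from points to families. By Lemma \ref{represent}, the class $\kappa$ is a linear form on $\XX_\bal$. Let $\cc\subset R$ be its image. The formation of $\cc$ commutes with base change, and at an $\OO$-point we have $\cc=\pi^{\ind(\kappa)}\OO$.

\subsection{From the balanced to the unbalanced Selmer groups}
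\begin{prop}\label{compare}
At every $\OO$-point and for every $\xi$, we have
\[
\cc^2\subseteq\Fitt_1(\XX_\bal),\qquad\Col^\xi(\kappa)^2\cdot\Fitt_1(\XX_\bal)=\cc^2\cdot\Fitt_0(\XX_\xi).
\]
If $\kappa\neq0$ and $\Col^\xi(\kappa)=0$, then $\XX_\xi$ has rank two.
\end{prop}
\begin{proof}
We may assume that $\kappa\neq0$. The inclusion is Theorem \ref{point}. Let $z$ generate $\Sel_\bal(V)$, let $t=\len(\XX_{\bal,\tors})$, and let $\delta$ be the valuation of the image of $z$ in $H^1(\Q_p,D_\xi)\cong\OO$. Then $\ord\Col^\xi(\kappa)=\ind(\kappa)+\delta$.

Put $F_3=F^\bal\cap F^\xi$ and $F_5=F^\bal+F^\xi=F_3^\perp$, and use the indices $3$ and $5$ for their Selmer groups. In the Greenberg--Wiles formula \cite[Theorem 2.19]{DDT}, the prime $p$ contributes $5j$ and the real place contributes $-4j$. So for all $j\geq 1$,
\begin{equation}\label{GW}
\len(\XX_5/\pi^j)=\len(\XX_3/\pi^j)+j .
\end{equation}
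Since $F^\bal/F_3\cong F_5/F^\xi\cong D_\xi$, global duality gives exact sequences
\begin{gather*}
\Sel_\bal(V)\to H^1(\Q_p,D_\xi)\to\XX_5\to\XX_\bal\to0,\\
\Sel_5(V)\to H^1(\Q_p,D_\xi)\to\XX_\xi\to\XX_3\to0 .
\end{gather*}

Suppose that $\delta$ is finite. The first sequence shows that $\XX_5$ has rank one, with torsion of length $\delta+t$, and that $\Sel_5(V)=\OO z$. By \eqref{GW}, $\XX_3$ is finite of length $\delta+t$. The second sequence then gives $\len\XX_\xi=2\delta+t$, which is the required equality.

Suppose that $\delta=\infty$. Then $\Sel_3(V)=\Sel_\bal(V)$ has rank one, and $\Sel_5(V)$ has rank two by \eqref{GW}. By the reciprocity law, the image of $\Sel_5(V)$ in the hyperbolic plane
\[
H^1(\Q_p,F^\bal/F_3)\oplus H^1(\Q_p,F^\xi/F_3)
\]
is isotropic. It has rank one, so it lies in one of the two summands. It is not in the first, because $\Sel_\bal(V)$ has rank one. Hence $\Sel_\xi(V)=\Sel_5(V)$ has rank two, and both sides of the equality vanish.
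\end{proof}

\subsection{From points to height one primes}
For a height one prime $P$ of $R$, let $v_P$ be its valuation, extended to ideals, with $v_P(0)=\infty$.

\begin{lemma}\label{valuative}
Let $I$ and $I'$ be ideals of $R$. If $\nu(I)\OO\subseteq\nu(I')\OO$ for every $\OO$-point $\nu$ of $R$, then $v_P(I)\geq v_P(I')$ for every $P$.
\end{lemma}
\begin{proof}
Suppose that $y\in I$ has $v_P(y)<v_P(I')$. The ring $R_1=R[I'/y]$ is contained in $R_P$, and $I'/y\subset PR_P$. So $R_1$ maps onto $R/P$, and it has a maximal ideal $\mathfrak n$ with finite residue field which contains $I'/y$ and the maximal ideal of $R$.

The element $py$ is a non-zero-divisor in the completion $\hat R_1$ at $\mathfrak n$. Let $\mathfrak q\subset\hat R_1$ be a prime which is maximal among those not containing $py$. Then $\hat R_1/\mathfrak q$ is a complete local domain of dimension one and characteristic zero, with finite residue field. It is therefore finite over $\Z_p$. Its normalization gives an $\OO$-point $\nu$ of $R$ with $\nu(y)\neq0$ and $\nu(I')\subseteq\pi\,\nu(y)\OO$. This contradicts the hypothesis.
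\end{proof}

\subsection{Proof of the main results}
\begin{teo}\label{mainbody}
Suppose that $\kappa\neq0$ over $R$. Then $\XX_\bal$ and $\Sel_\bal(V)$ have rank one. For every height one prime $P$ of $R$, the integer
\[
m_P=2\len\big(\Sel_\bal(V)/R\kappa\big)_P-\len(\XX_{\bal,\tors})_P
\]
is non-negative, and for every $\xi\in\{\Hf,\Hg,\Hh\}$ we have
\begin{equation}\label{final}
2v_P(\Lp^\xi)=\len(\XX_\xi)_P+m_P+2v_P(c_0)\quad\text{in }\Z\cup\{\infty\}.
\end{equation}
\end{teo}
\begin{proof}
The ideal $\cc$, the element $\Col^\xi(\kappa)$ and the Fitting ideals commute with base change, by Lemma \ref{represent}. Proposition \ref{compare} and Lemma \ref{valuative} therefore give
\begin{gather*}
2v_P(\cc)\geq v_P(\Fitt_1\XX_\bal),\\
2v_P(\Col^\xi(\kappa))+v_P(\Fitt_1\XX_\bal)=2v_P(\cc)+v_P(\Fitt_0\XX_\xi).
\end{gather*}
As $\cc\neq0$, the first line shows that $\XX_\bal$ has rank at most one. It carries the non-zero linear form $\kappa$, so it has rank one, and so does its dual $\Sel_\bal(V)$.

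Over the discrete valuation ring $R_P$, the valuations of $\cc$, $\Fitt_1\XX_\bal$ and $\Fitt_0\XX_\xi$ are the lengths of $\Sel_\bal(V)/R\kappa$, $\XX_{\bal,\tors}$ and $\XX_\xi$ respectively. The first line thus says that $m_P\geq0$. The second, with Theorem \ref{ERL}, gives \eqref{final}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Part (a) is the inequality $m_P\geq0$. If some $\Lp^\xi$ is non-zero, then $\kappa\neq0$ by Theorem \ref{ERL}, and \eqref{final} gives (b). Under the hypothesis of (c), each $P$ has $v_P(\Lp^\xi)=0$ for some $\xi$. Then \eqref{final} forces $m_P=v_P(c_0)=0$. These two numbers do not depend on $\xi$, so all four equalities hold.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
Let $F$ be the submodule attached to the range containing $\nu$. Its Hodge--Tate weights are positive, and those of $V_\nu/F$ are not. By Lemma \ref{Hg}, the space $H^1_f(\Q_p,V_\nu[1/p])$ is contained in $H^1(\Q_p,F[1/p])$. Both have dimension four, so they are equal. The group $H^1(\Q_p,F\otimes\Q_p/\Z_p)$ is divisible by (Loc), and the local groups at $q\mid N$ vanish. Hence $S_\nu$ is the Pontryagin dual of $\XX_F$. Parts (a) and (b) are now Theorem \ref{thmA} for $R=\OO$. Part (c) follows from Theorem \ref{ERL} and the last assertion of Proposition \ref{compare}.
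\end{proof}

\begin{thebibliography}{BKLPR}
\bibitem[ABCL]{ABCL} R. Alonso, K. B\"uy\"ukboduk, A. Cauchi, A. Lei, \emph{Trito-non-ordinary Iwasawa theory of diagonal cycles}, arXiv:2511.11511.
\bibitem[ACR]{ACR} R. Alonso, F. Castella, \'O. Rivero, \emph{The diagonal cycle Euler system for $\mathrm{GL}_2\times\mathrm{GL}_2$}, arXiv:2106.05322.
\bibitem[BE77]{BE77} D. Buchsbaum, D. Eisenbud, \emph{Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension 3}, Amer. J. Math. 99 (1977).
\bibitem[BK90]{BK90} S. Bloch, K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, 1990.
\bibitem[BKLPR]{BKLPR} M. Bhargava, D. Kane, H. Lenstra, B. Poonen, E. Rains, \emph{Modeling the distribution of ranks, Selmer groups, and Shafarevich--Tate groups of elliptic curves}, Camb. J. Math. 3 (2015).
\bibitem[BSV20]{BSV20} M. Bertolini, M. A. Seveso, R. Venerucci, \emph{Diagonal classes and the Bloch--Kato conjecture}, M\"unster J. Math. 13 (2020).
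\bibitem[BSV22]{BSV22} M. Bertolini, M. A. Seveso, R. Venerucci, \emph{Reciprocity laws for balanced diagonal classes}, Ast\'erisque 434 (2022).
\bibitem[Car86]{Car86} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'ENS 19 (1986).
\bibitem[CD]{CD} F. Castella, K. T. Do, \emph{Diagonal cycles and anticyclotomic Iwasawa theory of modular forms}, arXiv:2303.06751.
\bibitem[Dar92]{Dar92} H. Darmon, \emph{A refined conjecture of Mazur--Tate type for Heegner points}, Invent. Math. 110 (1992).
\bibitem[DDT]{DDT} H. Darmon, F. Diamond, R. Taylor, \emph{Fermat's Last Theorem}, in Elliptic curves, modular forms and Fermat's Last Theorem, International Press, 1997.
\bibitem[DR16]{DR16} H. Darmon, V. Rotger, \emph{Elliptic curves of rank two and generalised Kato classes}, Res. Math. Sci. 3 (2016).
\bibitem[DR17]{DR17} H. Darmon, V. Rotger, \emph{Diagonal cycles and Euler systems II}, J. Amer. Math. Soc. 30 (2017).
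\bibitem[DR22]{DR22} H. Darmon, V. Rotger, \emph{$p$-adic families of diagonal cycles}, Ast\'erisque 434 (2022); arXiv:2207.01314.
\bibitem[Gre94]{Gre94} R. Greenberg, \emph{Iwasawa theory and $p$-adic deformations of motives}, Proc. Sympos. Pure Math. 55 (1994).
\bibitem[How04]{How04} B. Howard, \emph{The Heegner point Kolyvagin system}, Compos. Math. 140 (2004).
\bibitem[Hsi21]{Hsi21} M.-L. Hsieh, \emph{Hida families and $p$-adic triple product $L$-functions}, Amer. J. Math. 143 (2021).
\bibitem[JNS]{JNS} D. Jetchev, J. Nekov\'a\v r, C. Skinner, work on anticyclotomic Euler systems, as described in \cite{ACR}.
\bibitem[KLZ17]{KLZ17} G. Kings, D. Loeffler, S. L. Zerbes, \emph{Rankin--Eisenstein classes and explicit reciprocity laws}, Camb. J. Math. 5 (2017).
\bibitem[Kol90]{Kol90} V. Kolyvagin, \emph{Euler systems}, The Grothendieck Festschrift II, 1990.
\bibitem[Liu16]{Liu16} Y. Liu, \emph{Hirzebruch--Zagier cycles and twisted triple product Selmer groups}, Invent. Math. 205 (2016).
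\bibitem[LLZ15]{LLZ15} A. Lei, D. Loeffler, S. L. Zerbes, \emph{Euler systems for modular forms over imaginary quadratic fields}, Compos. Math. 151 (2015).
\bibitem[Loe17]{Loe17} D. Loeffler, \emph{Images of adelic Galois representations for modular forms}, Glasg. Math. J. 59 (2017).
\bibitem[Mar24]{Mar24} L. Marannino, \emph{Explicit reciprocity laws for diagonal classes: higher level cases}, arXiv:2402.13648.
\bibitem[Mar25]{Mar25} L. Marannino, \emph{Diagonal cycles and anticyclotomic twists of modular forms at inert primes}, arXiv:2507.22755.
\bibitem[MR04]{MR04} B. Mazur, K. Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math. Soc. 168 (2004).
\bibitem[NN16]{NN16} J. Nekov\'a\v r, W. Nizio\l, \emph{Syntomic cohomology and $p$-adic regulators for varieties over $p$-adic fields}, Algebra Number Theory 10 (2016).
\bibitem[Och05]{Och05} T. Ochiai, \emph{Euler system for Galois deformations}, Ann. Inst. Fourier 55 (2005).
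\bibitem[Oht00]{Oht00} M. Ohta, \emph{Ordinary $p$-adic \'etale cohomology groups attached to towers of elliptic modular curves II}, Math. Ann. 318 (2000).
\bibitem[TW95]{TW95} R. Taylor, A. Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. 141 (1995).
\bibitem[Wan20]{Wan20} H. Wang, \emph{Arithmetic level raising on triple product of Shimura curves and Gross--Kudla--Schoen diagonal cycles I, II}, arXiv:2004.00555 and arXiv:2004.14916.
\bibitem[Wil95]{Wil95} A. Wiles, \emph{Modular elliptic curves and Fermat's Last Theorem}, Ann. of Math. 141 (1995).
\end{thebibliography}

\end{document}
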